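\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\l{\lambda}
\def\e{\varepsilon}
\def\cH{\mathcal H}
\def\div{{\rm div}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Non-discrete spectrum of nonlinear Laplacians]{Non-discrete spectrum for the Finsler-Laplacian and for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the eigenvalues of a nonlinear Laplacian need not form a discrete set. On $\Sp^n$, $n\ge2$, there are smooth reversible Finsler metrics, arbitrarily close to the round one, whose spectrum contains a Cantor set starting at the first eigenvalue. For each $1<p\le 3/2$ there is a bounded planar domain on which the Dirichlet $p$-Laplacian has infinitely many eigenvalues in a bounded interval.
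\end{abstract}

\maketitle

\section{Introduction}

On a compact Riemannian manifold the spectrum of the Laplacian is a discrete sequence, and the min-max principle produces all of it. Its first nonzero term $\l_1$ was bounded below in terms of curvature and diameter by Lichnerowicz \cite{Lic}, Li-Yau \cite{LY}, Zhong-Yang \cite{ZY} and Bakry-Qian \cite{BQ}, among others. Wang and Xia \cite{WX} proved that the sharp form of these bounds holds for the nonlinear Laplacian of a Finsler manifold, with Ohta's weighted Ricci curvature $Ric_N$ \cite{Oh} in place of the Ricci curvature. Thus the lower bound for $\l_1$ is the same as in the linear theory. This paper is about the spectrum above $\l_1$.

The eigenvalue problem for the Finsler-Laplacian goes back to Shen \cite{Sh} and Ge-Shen \cite{GS}. Following Gromov \cite{Gr}, Krist\'aly-Shen-Yuan-Zhao \cite{KSYZ} constructed and estimated sequences of min-max eigenvalues tending to infinity. They point out that these sequences might miss some eigenvalues. The basic question is whether the set of all eigenvalues is discrete.

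The same question is a long-standing open problem for the Dirichlet $p$-Laplacian on a bounded domain $\Omega$,
\begin{equation}\label{plap}
-\div(|\nabla u|^{p-2}\nabla u)=\l|u|^{p-2}u,\qquad u\in W^{1,p}_0(\Omega)\setminus\{0\};
\end{equation}
see Lindqvist \cite{Lin}. Here the first eigenvalue is isolated \cite{An,Lin}, and there is again a min-max sequence tending to infinity \cite{GP}. Eigenvalues outside this sequence were found by Binding-Rynne \cite{BR} for a periodic problem with a potential, and recently by Bobkov \cite{Bo} for \eqref{plap} on rectangles with $p$ close to $2$. Brasco-Franzina \cite{BF} obtained a non-discrete spectrum for a different problem, normalized in $L^q$ with $q<p$, on a set with infinitely many components. To our knowledge, discreteness has remained open both for the Finsler-Laplacian and for \eqref{plap}.

We answer both questions in the negative. Our first result is

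\begin{theorem}\label{thm1}
Let $n\ge2$ and let $m$ be the standard measure on $\Sp^n$. For every even function $\sigma\in C^\infty(\Sp^{n-1})$ that is close enough to the constant $n$ in $C^2$, there is a smooth reversible Finsler metric $F_\sigma$ on $\Sp^n$ with the following properties.
\begin{itemize}
\item[(i)] Every critical value of $\sigma$ is an eigenvalue of the Finsler-Laplacian of $(\Sp^n,F_\sigma,m)$.
\item[(ii)] If $\min\sigma\le n$, then $\l_1=\min\sigma$.
\item[(iii)] $F_\sigma$ tends to the round metric in $C^\infty$ as $\sigma\to n$ in $C^\infty$.
\end{itemize}
In particular, for any $N\in(n,\infty]$ and $\e>0$ there is such a metric with $Ric_N\ge n-1-\e$ whose spectrum contains a Cantor set with least element $\l_1$.
\end{theorem}

So the eigenvalue estimated in \cite{WX} need not be isolated, even near the equality case. Moreover, no sequence can exhaust the spectrum.

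In Theorem \ref{thm1} we are free to choose the nonlinearity. In \eqref{plap} the equation is fixed and only the domain can vary, which makes the problem much harder. Our main result is

\begin{theorem}\label{thm2}
For every $1<p\le\frac32$ there is a bounded connected open set $\Omega\subset\R^2$ such that \eqref{plap} has a bounded, strictly increasing, infinite sequence of eigenvalues.
\end{theorem}

All but finitely many of these eigenvalues lie outside the min-max sequence. The domain has infinitely many holes. We do not settle the case of smooth domains, or the remaining values of $p$. The restriction $p\le3/2$, as opposed to $p<2$, is used only in Lemma \ref{dense}.

We outline the proof of Theorem \ref{thm2}. We minimize the Rayleigh quotient among functions with $v(-z)=-v(z)$, on a domain symmetric in both axes. The function $u$ made of the first eigenfunctions of the two halves is a critical point, and we start from a domain where it is unstable. We then add a potential at a small distance $d$ from the nodal line of $u$. A perturbation of amplitude $td$ pays a price proportional to
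$$|1+t|^p+|1-t|^p-2=p(p-1)t^2+2\binom p4t^4+\cdots,$$
and $\binom p4>0$ for $1<p<2$. The strength of the potential can therefore be tuned so that the energy goes up at amplitudes comparable to $d$, while $u$ stays unstable at smaller amplitudes. We replace the potential by small holes and repeat at a much smaller scale. Between any two of the resulting barriers there is a local minimum.

The replacement of a potential by holes is the ``strange term'' of Cioranescu-Murat \cite{CM}; see \cite{AB} for the nonlinear case. Our use of the weighted second variation follows Tak\'a\v c \cite{Ta}. The main difficulty is that homogenization controls energies but not second variations, and we need the latter to continue the induction. This is handled in Lemma \ref{dense} and Proposition \ref{holes}.

Section 2 collects the preliminaries. Theorem \ref{thm1} is proved in Section 3 and Theorem \ref{thm2} in Section 4.

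\section{Preliminaries}

\subsection{The Finsler-Laplacian}
A Finsler metric $F$ on a closed manifold $M$ is determined by its dual norm $F^*$. This can be any function on $T^*M$ that is positive, smooth and positively $1$-homogeneous off the zero section, with $\partial_\xi^2F^{*2}$ positive definite. The metric is \emph{reversible} if $F^*$ is even. Given a smooth measure $m$, one sets
$$\nabla u=\tfrac12\partial_\xi F^{*2}(x,du),\qquad \Delta_mu=\div_m(\nabla u).$$
A number $\l$ is an \emph{eigenvalue} if $-\Delta_mu=\l u$ has a nonzero weak solution. If $\l\ne0$, then $\int u\,dm=0$ and $\int F^{*2}(du)\,dm=\l\int u^2dm$. For $N>\dim M$, the curvature $Ric_N$ depends continuously on finitely many derivatives of $F$; see \cite{Oh,WX}.

\subsection{The first eigenfunction of the $p$-Laplacian}
Let $1<p<2$ and $\Delta_pu=\div(|\nabla u|^{p-2}\nabla u)$. Let $G\subset\R^2$ be a smooth bounded domain, $\delta_G={\rm dist}(\cdot,\partial G)$, and $V\ge0$ a bounded function. The minimum $\l$ of
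\begin{equation}\label{R}
R(v)=\frac{\int_G|\nabla v|^p+V|v|^p}{\int_G|v|^p}
\end{equation}
over $W_0^{1,p}(G)\setminus\{0\}$ is attained exactly at the multiples of one positive function $u$; see \cite{AH,Lin}. We normalize $\|u\|_p=1$. Then $-\Delta_pu+Vu^{p-1}=\l u^{p-1}$. We use three standard facts.
\begin{itemize}
\item[(F1)] Extended by zero, $u$ satisfies $-\Delta_pu\le\l u^{p-1}$ in $\R^2$. Hence $\sup_{B_{1/2}(z)}u\le C\|u\|_{L^p(B_1(z))}$, where $C$ depends only on $p$ and an upper bound for $\l$ \cite{Se}. Comparison with a solution of $-\Delta_pw={\rm const}$ gives $u\le C\delta_G$, where $C$ depends also on $G$ but not on $V$.
\item[(F2)] Bounded solutions of $-\Delta_pu=h$ with bounded $h$ satisfy local $C^{1,\alpha}$ estimates. These hold up to any smooth part of the boundary on which $u=0$ \cite{Lb}.
\item[(F3)] Nonnegative solutions of our equation satisfy the strong maximum principle and the Hopf lemma \cite{Va}. In particular $u\ge c\delta_G$, and $\nabla u\neq0$ on $\partial G$.
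\end{itemize}

\subsection{The Taylor remainder}
For $a,b$ both in $\R$ or both in $\R^2$, and $t>0$, put
$$B_t(a,b)=t^{-2}\big(|a+tb|^p-|a|^p-pt|a|^{p-2}a\cdot b\big),\qquad B_0=\lim_{t\to0}B_t .$$
For $a\ne0$, $B_0(a,\cdot)$ is a positive definite quadratic form. In the scalar case it is $c_p|a|^{p-2}b^2$, with $c_p=p(p-1)/2$. Also $B_0(0,b)=\infty$ for $b\neq0$. With constants depending only on $p$,
\begin{equation}\label{Bt}
B_t(a,b)\asymp(|a|+t|b|)^{p-2}|b|^2 .
\end{equation}
The function $B$ is lower semicontinuous in $(t,a,b)$ and convex in $b$. By Ioffe's theorem \cite{Io}, if $t_k\to0$, $a_k\to a$ uniformly and $b_k\rightharpoonup b$ in $L^p$ on a bounded set, then
\begin{equation}\label{ioffe}
\liminf\int B_{t_k}(a_k,b_k)\ge\int B_0(a,b).
\end{equation}
Let $\Phi_t(r)=(1+t|r|)^{p-2}|r|^2$. This function is convex, and \eqref{Bt} gives
\begin{equation}\label{BPhi}
c\,\Phi_t(b)\le B_t(a,b)\le C|a|^{p-2}\Phi_t(b)\quad\hbox{for bounded }a.
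\end{equation}

\begin{lemma}\label{cpt}
Let $t_k\ge0$, $t_k\to0$, and let $u_k\to u$ in $C^1(\overline G)$ with $u_k\ge c\delta_G$. Suppose that $\int_G\Phi_{t_k}(\phi_k)+\Phi_{t_k}(\nabla\phi_k)\le C$. Then, along a subsequence, $\phi_k\rightharpoonup\phi$ in $W^{1,p}(G)$ and
$$\int_GB_{t_k}(u_k,\phi_k)\to\int_GB_0(u,\phi).$$
\end{lemma}

\begin{proof}
Since $|r|^p\le C(1+\Phi_t(r))$ for $t\le 1$, the sequence is bounded in $W^{1,p}$. We may assume that it converges weakly and a.e. For $r>0$ we have $\Phi_t'(r)\le2\Phi_t(r)/r$, and $\Phi_t(r)/r$ is increasing. So $h_k=\Phi_{t_k}(\phi_k)$ satisfies
$$|\nabla h_k|\le2h_k+2\Phi_{t_k}(\nabla\phi_k),$$
and is bounded in $W^{1,1}(G)$. This space embeds compactly in $L^1(G,\delta_G^{p-2})$, because the traces on the curves $\{\delta_G=r\}$ are uniformly bounded in $L^1$ and $r^{p-2}$ is integrable at $0$. By \eqref{BPhi}, $B_{t_k}(u_k,\phi_k)\le C\delta_G^{p-2}h_k$. The claim follows by generalized dominated convergence.
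\end{proof}

\section{Proof of Theorem \ref{thm1}}

We use polar coordinates $(r,\omega)\in(0,\pi)\times\Sp^{n-1}$ and the band $U=\{\pi/6\le r\le\pi/3\}$. For a Riemannian co-metric $H$, let $L_Hu=\div_m(\frac12\partial_\xi H(du))$. This is a linear operator.

\begin{lemma}\label{family}
For $\l$ near $n$ there are Riemannian co-metrics $H_\l$ and smooth functions $u_{\l,a}$, depending smoothly on $\l$ and linearly on $a\in\R^n$, such that:
\begin{itemize}
\item[(a)] $H_\l$ is nondecreasing in $\l$, and is the round co-metric if $\l=n$ or outside a compact subset of the interior of $U$;
\item[(b)] $-L_{H_\l}u_{\l,a}=\l u_{\l,a}$, and the first nonzero eigenvalue of $-L_{H_\l}$ is $\min\{\l,n\}$;
\item[(c)] for $x\in U$, the map $T_{\l,x}a=du_{\l,a}(x)$ is an isomorphism from $\R^n$ to $T_x^*\Sp^n$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a smooth $\beta\ge0$, $\beta\not\equiv0$, supported in $(\pi/6,\pi/3)$. For small $|\tau|$ consider
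$$H=\xi_r^2+(1+\tau\beta(r))\frac{|\xi_\omega|^2}{\sin^2r}.$$
The operator $-L_H$ preserves the functions of the form $h(r)\<a,\omega\>$. Its lowest eigenvalue on them is
$$\mu(\tau)=\min_h\frac{\int_0^\pi\big(h'^2+(n-1)(1+\tau\beta)h^2\sin^{-2}r\big)\sin^{n-1}r\,dr}{\int_0^\pi h^2\sin^{n-1}r\,dr}.$$
This eigenvalue of the radial problem is simple, so $\mu(\tau)$ and the minimizer $h_\tau$ depend smoothly on $\tau$. We have $h_0=\sin r$, $\mu(0)=n$ and $\mu'(0)>0$. Take $\l=\mu(\tau)$ as the parameter and put $u_{\l,a}=h_\tau(r)\<a,\omega\>$.

Now (a) is clear. The function $\cos r$ remains an eigenfunction with eigenvalue $n$. This accounts for the $n+1$ eigenvalues near $n$, and the other nonzero eigenvalues stay larger, which gives (b). Finally, (c) holds because $h_\tau h_\tau'\ne0$ on $U$ for small $\tau$.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm1}.}
Extend $\sigma$ to $\R^n\setminus\{0\}$ as a $0$-homogeneous function. For $x\in U$ and $\xi\ne0$ consider the equation
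\begin{equation}\label{Lam}
\Lambda=\sigma\big(T_{\Lambda,x}^{-1}\xi\big).
\end{equation}
If $\sigma$ is $C^1$-close to $n$, the right side is a contraction in $\Lambda$. So there is a unique solution $\Lambda(x,\xi)$ near $n$. It is smooth, and it is even and $0$-homogeneous in $\xi$. Define
$$F_\sigma^{*2}(x,\xi)=H_{\Lambda(x,\xi)}(x,\xi)\quad\hbox{for }x\in U,$$
and use the round co-metric outside $U$. By (a), this function is smooth off the zero section. For each $k\ge2$ it is $C^k$-close to the round co-metric if $\sigma$ is $C^k$-close to $n$. Hence it defines a reversible Finsler metric, and (iii) holds.

Let $a$ be a critical point of $\sigma$, and put $\l=\sigma(a)$ and $u=u_{\l,a}$. For $x\in U$ and $\xi=du(x)$, uniqueness in \eqref{Lam} gives $\Lambda(x,\xi)=\l$. Differentiating \eqref{Lam} and using $d\sigma(a)=0$ gives $\partial_\xi\Lambda(x,\xi)=0$. Therefore $\partial_\xi F_\sigma^{*2}(du)=\partial_\xi H_\l(du)$ on all of $\Sp^n$. It follows that $\Delta_mu=L_{H_\l}u=-\l u$, which proves (i).

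Let $\l_0=\min\sigma\le n$. Then $F_\sigma^{*2}\ge H_{\l_0}$ by (a). By (b), $\int F_\sigma^{*2}(dv)\,dm\ge\l_0\int v^2dm$ for all $v$ of mean zero. Thus every nonzero eigenvalue is at least $\l_0$, and (ii) follows from (i).

For the last statement, let $e\ge0$ be a smooth function vanishing exactly on the middle-thirds Cantor set $\mathcal C$. The function $E(t)=\int_0^te$ is strictly increasing. Take $\sigma(a)=n+\eta E(a_1^2)$ with $\eta>0$ small. Its critical values include the Cantor set $n+\eta E(\mathcal C)$, whose least element is $\min\sigma=n$. The curvature bound follows from (iii).
\qed

\section{Proof of Theorem \ref{thm2}}

Fix $1<p\le3/2$ and write $z=(x,y)$. We call a set or function \emph{symmetric} if it is invariant under $y\mapsto-y$. Subsets of the axis $\{x=0\}$ are identified with subsets of $\R$.

\subsection{Configurations and the second variation}
Let $\Sigma=\{0\}\times\{3<|y|<4\}$. Let $D\subset\{x>0\}$ be a smooth, bounded, simply connected, symmetric domain containing $(0,1)\times\{2<|y|<5\}$. It will be chosen in Lemma \ref{start}.

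A \emph{configuration} is a pair $(K,V)$. Here $K\subset D$ is a symmetric finite union of disjoint closed discs, and $V\ge0$ is a symmetric bounded function with compact support in $G=D\setminus K$. Put
$$\Omega_K=G\cup\Sigma\cup(-G).$$
Let $X_K$ be the space of restrictions to $G$ of functions $v\in W_0^{1,p}(\Omega_K)$ with $v(-z)=-v(z)$. Points have zero $p$-capacity, so $X_K$ consists of the $v\in W^{1,p}(G)$ whose trace vanishes on $\partial G\setminus\Sigma$ and is odd on $\Sigma$. We extend such functions by zero to $K$. Jensen's inequality on horizontal lines gives
\begin{equation}\label{poinc}
\int\Phi_t(\phi)\le C\int\Phi_t(\nabla\phi)\qquad(\phi\in X_K,\ t\ge0).
\end{equation}
With $R$ as in \eqref{R}, define
$$s(v)=\frac{\|v\|_{L^p(\Sigma)}}{\|v\|_{L^p(G)}},\qquad f(s)=\inf\{R(v):v\in X_K\setminus\{0\},\ s(v)=s\}.$$
The trace operator is compact, so the infimum is attained.

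Let $\l$ and $u$ be as in Section 2.2. Thus $\l=f(0)$. The function $u$ is symmetric, so $g(y)=\partial_xu(0,y)$ is even and positive on $\overline\Sigma$. For $\phi\in X_K$,
\begin{equation}\label{crit}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\phi+(V-\l)u^{p-1}\phi=-\int_\Sigma g^{p-1}\phi=0 .
\end{equation}
Hence, for $v=u+t\phi$ and $t>0$,
\begin{equation}\label{exp}
\int|\nabla v|^p+(V-\l)|v|^p=t^2J_t(\phi),
\end{equation}
where
$$J_t(\phi)=\int B_t(\nabla u,\nabla\phi)+(V-\l)B_t(u,\phi).$$

The critical set $Z=\{\nabla u=0\}$ is a compact subset of $G$. Off $Z$, write $B_0(\nabla u,b)=Ab\cdot b$ with $A$ a symmetric matrix. Its eigenvalues are comparable to $|\nabla u|^{p-2}$, and $A\nabla u=c_p|\nabla u|^{p-2}\nabla u$. Let
$$\cH=\Big\{\phi\in X_K:\ \|\phi\|^2:=\int B_0(\nabla u,\nabla\phi)<\infty\Big\},\qquad \cH_0=\Big\{\phi\in\cH:\int u^{p-1}\phi=0\Big\}.$$
The Hilbert space $\cH$ embeds continuously in $H^1(G)$, and its elements have $\nabla\phi=0$ a.e.\ on $Z$. The \emph{second variation} is $Q=J_0$, that is,
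$$Q(\phi)=\|\phi\|^2+c_p\int(V-\l)u^{p-2}\phi^2,\qquad\phi\in\cH.$$
The last term is weakly continuous. By \eqref{crit}, $Q(\phi+cu)=Q(\phi)$ for all $c\in\R$.

We need Picone's identity. Put $\psi=\phi/u$ and test the equation for $u$ with $\phi^2/u$. Near the parts of the boundary where $\phi$ vanishes, this is justified by Hardy's inequality. If $\phi\in\cH$ vanishes on $\Sigma$, we get
\begin{equation}\label{pic}
Q(\phi)=\int u^2A\nabla\psi\cdot\nabla\psi,
\end{equation}
which is positive unless $\phi\in\R u$. Now let $S$ be a finite union of open rectangles with disjoint closures in $D$, with $\partial S\subset G\setminus Z$ and $V=0$ outside $S$. Testing on $S\cap G$ only, we get for all $\phi\in\cH$
\begin{equation}\label{split}
Q(\phi)=\int_{S\cap G}u^2A\nabla\psi\cdot\nabla\psi+Q^{\rm out}(\phi).
\end{equation}
Here, with $\nu$ the outer normal of $S$,
$$Q^{\rm out}(\phi)=\int_{G\setminus S}\big(B_0(\nabla u,\nabla\phi)-c_p\l u^{p-2}\phi^2\big)+\int_{\partial S}\frac{\phi^2}{u}A\nabla u\cdot\nu .$$

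\begin{definition}
A \emph{window} is a nonempty symmetric set $O\subset\Sigma$ that is a finite union of open intervals with disjoint closures. A configuration is \emph{pinned by} $O$ if $Q(\phi)>0$ for all $\phi\in\cH\setminus\R u$ that vanish on $O$. It is \emph{unstable} if $Q(\phi)<0$ for some $\phi\in\cH$.
\end{definition}

By \eqref{pic}, every configuration is pinned by $\Sigma$.

\begin{lemma}\label{start}
The domain $D$ can be chosen so that $(\emptyset,0)$ is unstable.
\end{lemma}

\begin{proof}
Join a fixed smooth domain $D^+\subset\{y>1\}$ to its mirror image by a thin channel. This gives admissible domains $D_\e$ with $D_\e\cap\{y>1\}=D^+$ and $|D_\e\cap\{|y|\le1\}|\le\e$. Their eigenvalues $\l$ are bounded. By (F1), the eigenfunctions $u$ are uniformly bounded and $\delta:=\max_xu(x,0)\to0$ as $\e\to0$. Also $\int_{D^+}u^p\to\frac12$. By (F2) and (F3), along a subsequence $u$ converges to a positive solution $u_0$, locally in $C^1$ on $\overline{D^+}\cap\{y>1\}$. Moreover $g_0=\partial_xu_0>0$ on $\overline\Sigma$.

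Fix a symmetric smooth function $\zeta\ge0$, supported in small discs around $(0,\pm\frac72)$ where $\nabla u_0\ne0$, and not identically zero on $\Sigma$. Put $w=(u-\delta)_+$ and $\phi={\rm sgn}(y)(w+\tau\zeta)$. Then $\phi\in\cH$. Using the formula for $Q$ also for symmetric functions, we have
$$Q(\phi)=Q(w)+2\tau Q(w,\zeta)+\tau^2Q(\zeta).$$
Testing the equation with $w$ gives $Q(w)=c_p\l\delta\int u^{p-2}w\to0$. Next, $Q(\zeta)$ is bounded above, and
$$Q(w,\zeta)=c_p\int_{\{u>\delta\}}\big(|\nabla u|^{p-2}\nabla u\cdot\nabla\zeta-\l u^{p-2}w\zeta\big)\ \longrightarrow\ -c_p\int_\Sigma g_0^{p-1}\zeta<0 .$$
So $Q(\phi)<0$ if we take first $\tau>0$ and then $\e$ small.
\end{proof}

We fix this $D$ from now on.

\subsection{Test functions near the critical set}
The matrix $A$ blows up on $Z$, and $Z$ moves when the configuration changes. The next lemma provides test functions that are insensitive to this. The estimate \eqref{DS} in its proof is a variant of one of Damascelli-Sciunzi \cite{DS}.

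\begin{lemma}\label{dense}
Let $V=0$. The space $\cH^\circ$ of functions in $\cH$ whose gradient vanishes in a neighborhood of $Z$ is dense in $\cH$.
\end{lemma}

\begin{proof}
Let $q=|\nabla u|$, and fix $\zeta\in C_c^\infty(G)$ with $\zeta\ge0$ and $\zeta=1$ near $Z$. In $G\setminus Z$ the function $u$ is smooth, and differentiating its equation gives
$$\div(A\nabla\partial_iu)=-c_p\l u^{p-2}\partial_iu.$$
By Kato's inequality, $\div(A\nabla q)\ge-c_p\l u^{p-2}q$ there. Test this with $\zeta\chi_\delta$, where $\chi_\delta=\min\{1,(q/\delta-1)_+\}$. Since $\nabla\zeta$ is supported away from $Z$, we get $\int A\nabla q\cdot\nabla\chi_\delta\le C$ for small $\delta$. Thus $\int|\nabla\chi_\delta|^2\le C\delta^{1-p}$, and
\begin{equation}\label{DS}
\int q^{2-p}|\nabla\chi_\delta|^2\le C\delta^{3-2p}\le C .
\end{equation}

Let $\phi\in\cH$ be orthogonal to $\cH^\circ$. The field $b=A\nabla\phi$ is divergence free in $G\setminus Z$, so $\phi$ and $b$ are smooth there. Let $\gamma\subset G\setminus Z$ be a smooth Jordan curve. The flux of $b$ through $\gamma$ is the sum of its fluxes around the discs of $K$ enclosed by $\gamma$. To see this, test with a smoothed characteristic function of the region between them, which belongs to $\cH^\circ$.

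Let $z_i$ be the centers of the discs of $K$. For suitable constants $c_i$, put $b_0=\sum c_i(z-z_i)/|z-z_i|^2$. Then $b-b_0$ has zero flux through every such $\gamma$. Hence $b-b_0=\nabla^\perp h$ for a smooth function $h$ on $G\setminus Z$, and $\int_{G\setminus Z} q^{2-p}|\nabla h|^2<\infty$.

Since $(1-\zeta)\phi\in\cH^\circ$ and $\div\,b_0=0$ in $G$,
\begin{equation}\label{jac}
\|\phi\|^2=\int_{G\setminus Z}b\cdot\nabla(\zeta\phi)=\int_{G\setminus Z}\nabla^\perp h\cdot\nabla(\zeta\phi).
\end{equation}
Let $h_M$ be the truncation of $h$ at $\pm M$. The function $\chi_\delta h_M$ is locally Lipschitz in $G$, so $\int\nabla^\perp(\chi_\delta h_M)\cdot\nabla(\zeta\phi)=0$. By \eqref{DS}, the term containing $\nabla\chi_\delta$ is at most
$$CM\Big(\int_{\{\delta<q<2\delta\}}q^{p-2}|\nabla\phi|^2\Big)^{1/2},$$
which tends to $0$ with $\delta$. Letting $\delta\to0$ and then $M\to\infty$, we see that the right side of \eqref{jac} is zero. So $\phi=0$.
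\end{proof}

\subsection{Creating a barrier with a thin potential}
Let $(K,0)$ be a configuration and $O$ a window. For $\kappa>0$ and small $d>0$, put
$$S_d=(d,2d)\times O,\qquad V_d=\kappa d^{1-p}\,\mathbf 1_{S_d}.$$
Objects belonging to $(K,V_d)$ carry the index $d$, and those belonging to $(K,0)$ carry none.

We have $\l\le\l_d\le\l+\int V_du^p=\l+O(d^2)$. By (F1), $u_d\le C\delta_G$, so $V_du_d^{p-1}$ is uniformly bounded. By (F2) and the uniqueness of $u$,
\begin{equation}\label{C1}
\l_d\to\l,\qquad u_d\to u\ \hbox{ in }C^1(\overline G)\quad\hbox{as }d\to0 .
\end{equation}
In particular $u_d\ge c\delta_G$, and $\nabla u_d\neq0$ on $\overline{S_d}$.

For $t\in\{0,1\}$, the substitution $x=d\xi$ gives
\begin{equation}\label{scale}
\int V_dB_{td}(u_d,\phi)=\kappa\int_O\int_1^2B_t\big(d^{-1}u_d(d\xi,y),\phi(d\xi,y)\big)\,d\xi\,dy .
\end{equation}
Here $d^{-1}u_d(d\xi,y)\to\xi g(y)$ uniformly. This leads us to define
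$$P_t(\phi)=\int_O\int_1^2B_t\big(\xi g(y),\phi(0,y)\big)\,d\xi\,dy,\qquad Q_\kappa=Q+\kappa P_0 .$$

\begin{lemma}\label{limit}
Let $t\in\{0,1\}$, and let $d\to0$ along a sequence. Suppose that $\phi_d\in X_K$ satisfy
$$J^d_{td}(\phi_d)\le0,\qquad\int u^{p-1}\phi_d=0,\qquad\|\phi_d\|_{L^p(\Sigma)}\le C,\qquad td\,\phi_d\to0\ \hbox{ in }W^{1,p}.$$
Then a subsequence converges weakly in $W^{1,p}$ to some $\phi\in\cH_0$ with $Q(\phi)+\kappa P_t(\phi)\le0$.
\end{lemma}

\begin{proof}
Put $L_d^2=\int\Phi_{td}(\nabla\phi_d)$, and suppose first that $L_d$ is bounded. By \eqref{poinc}, Lemma \ref{cpt} applies. For the weak limit $\phi$ we have $\phi_d(d\xi,y)\to\phi(0,y)$ in $L^p((1,2)\times O)$, by compactness of the trace and the bound on $\partial_x\phi_d$. The conclusion follows from \eqref{ioffe}, Lemma \ref{cpt}, and Fatou's lemma in \eqref{scale}.

Suppose now that $L_d\to\infty$. Put $\tilde\phi_d=\phi_d/L_d$ and $\tau_d=td\,L_d$. Then $\tau_d^2\le\int|td\,\nabla\phi_d|^p\to0$. By homogeneity, $\int\Phi_{\tau_d}(\nabla\tilde\phi_d)=1$ and $J^d_{\tau_d}(\tilde\phi_d)\le0$. Dropping the nonnegative term with $V_d$ and using \eqref{BPhi}, we get
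$$c\le\int B_{\tau_d}(\nabla u_d,\nabla\tilde\phi_d)\le\l_d\int B_{\tau_d}(u_d,\tilde\phi_d).$$
By \eqref{ioffe} and Lemma \ref{cpt}, a subsequence converges to a nonzero $\tilde\phi\in\cH_0$ with $Q(\tilde\phi)\le0$. But $\tilde\phi$ vanishes on $\Sigma$, which contradicts \eqref{pic}.
\end{proof}

We also use the following standard fact.
\begin{itemize}
\item[(C)] Let $\mathcal L\subset\cH_0$ be a closed subspace, and let $Q'$ be the sum of $\|\cdot\|^2$ and a weakly continuous quadratic form. Let $\ell$ be a weakly continuous seminorm. If $Q'(\phi)>0$ for all nonzero $\phi\in\mathcal L$ with $\ell(\phi)=0$, then $Q'+C\ell^2\ge c\|\cdot\|^2$ on $\mathcal L$ for some $c,C>0$.
\end{itemize}
Here weak continuity is meant sequentially. If (C) failed, there would be unit vectors with $Q'(\phi_k)+k\ell(\phi_k)^2<1/k$. They would converge weakly to $0$, and then $Q'(\phi_k)\to1$, a contradiction. Note that the trace map $\cH\to L^r(\Sigma)$ is compact for every $r<\infty$.

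\begin{proposition}\label{barrier}
Let $(K,0)$ be unstable and pinned by $O$. Then there is a finite symmetric set $Y\subset O$ with the following property. For every window $O'\supset Y$ there are $\kappa,\rho>0$ such that, for all small $d$:
\begin{itemize}
\item[(a)] $f_d(\rho d)>\l_d$;
\item[(b)] $(K,V_d)$ is pinned by $O'$;
\item[(c)] $Q_d(\phi)<0$ for some $\phi\in\cH_d$ whose gradient vanishes near $Z_d$.
\end{itemize}
\end{proposition}

\begin{proof}
By (C) with $\ell=P_0^{1/2}$, we have $Q_\kappa\ge0$ for large $\kappa$. Let $\kappa_*$ be the least such $\kappa$. It is positive because $(K,0)$ is unstable.

The kernel of $Q_{\kappa_*}$ in $\cH_0$ is finite-dimensional. Since $(K,0)$ is pinned by $O$, no nonzero element of the kernel vanishes a.e.\ on $O$. Pick a nonzero element and a point of $O$ in the essential support of its trace. Pass to the proper subspace of elements vanishing near that point, and repeat. After symmetrizing, we obtain a finite set $Y\subset O$ such that no nonzero element of the kernel vanishes near $Y$. Let $O'\supset Y$ be a window. By (C), for all $\kappa$ close to $\kappa_*$,
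\begin{equation}\label{pinned}
Q_\kappa(\phi)>0\quad\hbox{for all }\phi\in\cH_0\setminus\{0\}\hbox{ that vanish on }O'.
\end{equation}

We claim that if $\rho$ is small and $\kappa=\kappa_*-\rho^4$, then
\begin{equation}\label{sphere}
Q(\phi)+\kappa P_1(\phi)>0\quad\hbox{for all }\phi\in\cH_0\hbox{ with }\|\phi\|_{L^p(\Sigma)}=\rho .
\end{equation}
Since $\binom p4>0$, there are $c,C>0$ such that for all real $r$
$$\tfrac12\big(|1+r|^p+|1-r|^p\big)-1\ge c_pr^2+cr^4-Cr^6 .$$
As $g$ is even and the trace of $\phi$ is odd, this gives
$$P_1(\phi)\ge P_0(\phi)+c\int_O\phi^4-C\int_O\phi^6 .$$
Suppose that \eqref{sphere} fails for some $\phi$. Then $Q(\phi)\le0$. By \eqref{pic} and (C) with $\ell=\|\cdot\|_{L^p(\Sigma)}$, we get $\|\phi\|\asymp\rho$. Hence
$$0\ge Q_{\kappa_*}(\phi)+c\int_O\phi^4-C\rho^6 .$$
By (C) again, $Q_{\kappa_*}(\phi)+C\|\phi\|^2_{L^4(O)}\ge c\rho^2$. Since $Q_{\kappa_*}\ge0$, either $Q_{\kappa_*}(\phi)\ge c\rho^2$ or $\int_O\phi^4\ge c\rho^4$, with a smaller $c$. Both are impossible for small $\rho$, which proves the claim. Fix $\rho$ and $\kappa$ so that \eqref{pinned} and \eqref{sphere} hold.

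Suppose that (a) fails along a sequence $d\to0$. Then there are $v_d\in X_K$ with $\|v_d\|_p=1$, $s(v_d)=\rho d$ and $R_d(v_d)\le\l_d$. Any weak limit $v$ has norm $1$, vanishes on $\Sigma$, and satisfies $\int|\nabla v|^p\le\l$. So, after changing signs, $v_d\to u$ in $W^{1,p}$; the convergence is strong because the norms of the gradients converge. Choose $c_d\to1$ so that $\phi_d=(c_dv_d-u_d)/d$ satisfies $\int u^{p-1}\phi_d=0$. By \eqref{exp}, Lemma \ref{limit} applies with $t=1$. The limit has $\|\phi\|_{L^p(\Sigma)}=\rho$, contradicting \eqref{sphere}.

Suppose that (b) fails along a sequence. Then there are $\phi_d\in\cH_d\setminus\R u_d$ vanishing on $O'$ with $Q_d(\phi_d)\le0$. By \eqref{pic}, their traces on $\Sigma$ are nonzero. Subtracting a multiple of $u_d$ and rescaling, we may assume $\int u^{p-1}\phi_d=0$ and $\|\phi_d\|_{L^p(\Sigma)}=1$. Lemma \ref{limit} with $t=0$ then contradicts \eqref{pinned}.

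For (c), recall that $\kappa<\kappa_*$. By Lemma \ref{dense} there is $\phi\in\cH^\circ$ with $Q_\kappa(\phi)<0$. By \eqref{C1}, $\nabla\phi$ vanishes near $Z_d$ for small $d$, and $A_d\to A$ uniformly on the support of $\nabla\phi$. Together with \eqref{scale}, this gives $Q_d(\phi)\to Q_\kappa(\phi)$.
\end{proof}

\subsection{Replacing the potential by holes}

\begin{proposition}\label{holes}
Let $(K,V)$ be a configuration with $V$ a positive multiple of $\mathbf 1_S$, where $S=(d,2d)\times O$ and $\nabla u\ne0$ on $\overline S$. Suppose that $f(s_*)>\l$ for some $s_*>0$, that $(K,V)$ is pinned by $O'$, and that $Q(\phi)<0$ for some $\phi\in\cH$ whose gradient vanishes near $Z$. Let $v\in X_K\setminus\{0\}$ be Lipschitz. Then there are configurations $(K_k,0)$ with $K\subset K_k\subset K\cup S$, and functions $v_k\in X_{K_k}$ with $|v_k|\le|v|$, such that
$$\l_k\to\l,\qquad R_k(v_k)\to R(v),\qquad s(v_k)\to s(v).$$
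For large $k$ we have $f_k(s_*)>\l_k$, and $(K_k,0)$ is unstable and pinned by $O'$.
\end{proposition}

\begin{proof}
All constructions are made in $\{y>0\}$ and then reflected.

\smallskip
\noindent\textbf{Step 1.} \emph{Concentrating the potential.}
Fix a large $k$. Divide each rectangle of $S$ into $j^2$ congruent cells. On each cell, replace $V$ by the function with the same integral that is constant on the concentric disc of radius $1/(kj)$ and zero elsewhere. As $j\to\infty$, these potentials stay bounded and converge weakly$^*$ to $V$. So the first eigenvalues converge, and by (F2) the first eigenfunctions converge in $C^1(\overline G)$. By compactness of minimizers, the inequality $f(s_*)>\l$ persists for large $j$.

Choose $j=j(k)$ so that the new potential $\tilde V$ satisfies $\tilde f(s_*)>\tilde\l$ and
$$|\tilde\l-\l|+\|\tilde u-u\|_{C^1(\overline G)}+|\tilde R(v)-R(v)|<1/k .$$
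Let $\Delta_k$ be the union of the concentric open discs of radius $2/(kj)$.

\smallskip
\noindent\textbf{Step 2.} \emph{Making holes.}
Keep $k$ fixed, and take a square grid of small mesh $\eta$. Consider the squares contained in a disc on which $\tilde V$ is a positive constant. From each remove the concentric closed disc $\overline{B_r}$ whose $p$-capacity in $\R^2$ is $\tilde V\eta^2$. Then $r\asymp\eta^{2/(2-p)}\ll\eta^2$. So the capacity of $\overline{B_r}$ relative to $B_{\eta^2}$ is $(1+o(1))\tilde V\eta^2$ as $\eta\to0$.

Let $w_\eta\rightharpoonup w$ in $W^{1,p}(G)$, with $w_\eta=0$ on the holes. We claim that
\begin{equation}\label{gam}
\liminf\int|\nabla w_\eta|^p\ge\int|\nabla w|^p+\tilde V|w|^p .
\end{equation}
The discs $B_{\eta^2}$ have total area $o(1)$. So the integral outside them has lower limit at least $\int|\nabla w|^p$. In one square, let $\bar w$ be the mean of $w_\eta$ on $\partial B_{\eta^2}$, and $\hat w$ its mean on the square. Averaging over circles gives
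$$\int_{B_{\eta^2}}|\nabla w_\eta|^p\ge(1+o(1))\tilde V\eta^2|\bar w|^p .$$
Poincar\'e's inequality on dyadic annuli bounds $|\bar w-\hat w|^p$ by $C\eta^{2(p-2)}$ times the integral of $|\nabla w_\eta|^p$ over the square. Hence $\sum\eta^2|\bar w-\hat w|^p\le C\eta^{2p-2}\to0$. Since $w_\eta\to w$ in $L^p$, the claim follows.

Conversely, let $\theta_\eta$ be $0$ on the holes, $1$ outside the discs $B_{\eta^2}$, and radial and $p$-harmonic in between. For Lipschitz $w$ we have $\theta_\eta w\to w$ in $L^p$, and equality holds in \eqref{gam}, as a limit, for $w_\eta=\theta_\eta w$.

These two facts show that the first eigenvalue of the perforated domain, without potential, tends to $\tilde\l$. They also show that its first eigenfunction tends to $\tilde u$ in $L^p$, and that the strict inequality at $s_*$ persists. By (F1) and (F2), the eigenfunctions converge in $C^1(\overline G\setminus\Delta_k)$. Choose $\eta=\eta(k)$ small, let $K_k$ be the union of $K$ and the holes, and put $v_k=\theta_\eta v$. We obtain all the assertions except instability and pinning, and in addition
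\begin{equation}\label{C1k}
\|u_k-u\|_{C^1(\overline G\setminus\Delta_k)}\to0 .
\end{equation}

\smallskip
\noindent\textbf{Step 3.} \emph{The second variation.}
Put $a=u^2A$ and $a_k=u_k^2A_k$. The matrix $a$ is bounded and uniformly positive on $S$. By \eqref{C1k}, $a_k-a\to0$ uniformly on $S\setminus\Delta_k$.

For $\psi\in H^1(S\setminus\overline{\Delta_k})$ there is $\hat\psi\in H^1(S)$ that has the same trace on $\partial S$, is constant on each disc of $\Delta_k$, and satisfies
\begin{equation}\label{freeze}
\int_Sa\nabla\hat\psi\cdot\nabla\hat\psi\le\Big(1+\frac C{\log k}\Big)\int_{S\setminus\Delta_k}a\nabla\psi\cdot\nabla\psi .
\end{equation}
Indeed, each cell contains at least $c\log k$ disjoint dyadic annuli around its disc. One of them carries at most a fraction $C/\log k$ of the energy of $\psi$ in the cell. Replace $\psi$ inside this annulus by its mean over the annulus, and interpolate on the annulus with a cutoff function. Poincar\'e's inequality gives \eqref{freeze}.

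We first prove instability. With $\phi$ as in the statement, put $\psi_k=\phi/u_k$ on $S\setminus\Delta_k$. Define $\phi_k=u_k\hat\psi_k$ in $S$ and $\phi_k=\phi$ outside $S$. On each disc of $\Delta_k$ this is a multiple of $u_k$. Outside $S$, its gradient vanishes near $Z_k$ for large $k$. So $\phi_k\in\cH_k$. By \eqref{C1k}, $Q_k^{\rm out}(\phi_k)\to Q^{\rm out}(\phi)$. Now \eqref{split} and \eqref{freeze} give $\limsup Q_k(\phi_k)\le Q(\phi)<0$.

To prove pinning, suppose that for infinitely many $k$ there are $\phi_k\in\cH_k\setminus\R u_k$ vanishing on $O'$ with $Q_k(\phi_k)\le0$. Subtracting a multiple of $u_k$, we may assume $\int_{G\setminus S}u^{p-1}\phi_k=0$. By \eqref{pic}, $\phi_k$ has nonzero trace on $\Sigma$, so we may normalize $\int_{G\setminus S}|\nabla\phi_k|^2=1$.

Along a subsequence, $\phi_k\rightharpoonup\phi_\infty$ in $H^1(G\setminus\overline S)$, and the two terms of $Q_k^{\rm out}(\phi_k)$ without derivatives converge. Put $\psi_k=\phi_k/u_k$. By \eqref{split} and \eqref{freeze}, $\hat\psi_k$ is bounded in $H^1(S)$. Let $\psi_\infty$ be a weak limit, and extend $\phi_\infty$ to $S$ by $u\psi_\infty$. The traces on $\partial S$ match. By \eqref{ioffe}, \eqref{split} and \eqref{freeze}, we get $\phi_\infty\in\cH$ and $Q(\phi_\infty)\le0$.

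Since $\phi_\infty$ vanishes on $O'$, it is a multiple of $u$. The condition $\int_{G\setminus S}u^{p-1}\phi_\infty=0$ then forces $\phi_\infty=0$. So the terms without derivatives tend to zero, and $Q_k(\phi_k)\le0$ gives $\int_{G\setminus S}B_0(\nabla u_k,\nabla\phi_k)\to0$. This contradicts the normalization.
\end{proof}

\subsection{The induction}
From now on all configurations have $V=0$. We write $\l(K)$ and $f_K$ for their data, and $R$ denotes the Rayleigh quotient without potential.

\begin{lemma}\label{step}
Let $(K,0)$ be unstable and pinned by $O$, and let $\e,s_0>0$. Then there are a set $K'\supset K$, a window $O'$ with $\overline{O'}\subset O$, a number $s'\in(0,\e)$ and a function $v\in X_{K'}$ such that:
\begin{itemize}
\item[(a)] $K'\setminus K\subset(0,\e)\times O$, and $(K',0)$ is unstable and pinned by $O'$;
\item[(b)] $\l(K')<\l(K)+\e$ and $f_{K'}(s')>\l(K')$;
\item[(c)] $s'<s(v)<s_0$, $R(v)<\l(K)$, and $v=0$ in a neighborhood of $\{0\}\times\overline{O'}$.
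\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be given by Proposition \ref{barrier}, and take $\phi\in\cH$ with $Q(\phi)<0$. By \eqref{Bt} and dominated convergence, $J_t(\phi)\to Q(\phi)$ as $t\to0$. So by \eqref{exp}, for small $t>0$ the function $v=u+t\phi$ satisfies $R(v)<\l(K)$ and $0<s(v)<s_0$. Since $Y$ has zero $p$-capacity, we can approximate $v$ by a Lipschitz function in $X_K$ that vanishes near $Y$ and satisfies the same inequalities. We call it $v$ again.

Choose a window $O'\supset Y$ with $\overline{O'}\subset O$, so small that $v$ vanishes near $\{0\}\times\overline{O'}$. Let $\kappa$ and $\rho$ be given by Proposition \ref{barrier}. We have $\int V_d|v|^p=O(d^{2-p})$. So for small $d$ the conclusions of that proposition hold, and also
$$2d<\e,\qquad\rho d<\min\{\e,s(v)\},\qquad R_d(v)<\l(K),\qquad\l_d<\l(K)+\e .$$
Put $s'=\rho d$. Apply Proposition \ref{holes} with $s_*=s'$, and take $K'=K_k$ and $v_k$ for large $k$.
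\end{proof}

\noindent\textit{Proof of Theorem \ref{thm2}.}
Start from $K_0=\emptyset$, $O_0=\Sigma$ and $s_0=1$, which is allowed by Lemma \ref{start} and \eqref{pic}. Given $K_j$, $O_j$ and $s_j$, apply Lemma \ref{step} with some $\e_j>0$ to obtain $K_{j+1}$, $O_{j+1}$, $s_{j+1}$ and $v_j$. Put $\l_j=\l(K_j)$. For $j\ge1$, put $\gamma_j=f_{K_j}(s_j)-\l_j>0$. We choose the $\e_j$ decreasing to $0$ and so small that
\begin{itemize}
\item $\e_j\le2^{-j-1}\gamma_i$ for $1\le i\le j$;
\item $v_i=0$ in a neighborhood of $[0,\e_j]\times\overline{O_j}$ for $i<j$.
\end{itemize}
The sequence $\l_j$ is nondecreasing, and its limit $\l_\infty$ satisfies $\l_\infty\le\l_j+\gamma_j/2$ for $j\ge1$. Thus
\begin{equation}\label{levels}
R(v_j)<\l_\infty<f_{K_j}(s_j),\qquad s_{j+1}<s(v_j)<s_j\qquad(j\ge1),
\end{equation}
and $s_j\to0$.

Let $Y_\infty=\{0\}\times\bigcap_j\overline{O_j}$. The holes accumulate only on $Y_\infty$, so $K_\infty=Y_\infty\cup\bigcup_jK_j$ is compact. Hence
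$$\Omega=\Omega_\emptyset\setminus\big(K_\infty\cup(-K_\infty)\big)$$
is a bounded open set. It is connected, because the holes are disjoint closed discs, locally finite in $D$, and $\Sigma\setminus Y_\infty\neq\emptyset$.

Let $X$ be the space of $v\in W_0^{1,p}(\Omega)$ with $v(-z)=-v(z)$. Restriction to $D$ maps $X$ into every $X_{K_j}$ and preserves the Rayleigh quotient. Each $v_j$ vanishes near $Y_\infty$ and near all later holes, so it extends to an element of $X$. For $j\ge1$ let
$$\mu_j=\min\{R(v):v\in X\setminus\{0\},\ s_{j+1}\le s(v)\le s_j\}.$$
The minimum is attained, at some $w_j$ with $\|w_j\|_{L^p(D)}=1$, because the embeddings into $L^p(D)$ and $L^p(\Sigma)$ are compact. By \eqref{levels}, $\mu_j<\l_\infty$. Also by \eqref{levels}, $R(v)>\l_\infty$ whenever $s(v)$ equals $s_j$ or $s_{j+1}$. So $s_{j+1}<s(w_j)<s_j$, and $w_j$ is a local minimizer of $R$ on $X$.

Therefore $w_j$ satisfies the weak form of \eqref{plap}, with $\l=\mu_j$, for all test functions that are odd under $z\mapsto-z$. For even test functions both sides vanish by symmetry. Hence $\mu_j$ is an eigenvalue of \eqref{plap} on $\Omega$.

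Finally, let $w$ be a weak limit of a subsequence of $w_j$. It has norm $1$ in $L^p(D)$. It vanishes on $\Sigma$, since $s_j\to0$, and on every $K_i$. So $w\in W_0^{1,p}(D\setminus K_i)$ and $R(w)\ge\l_i$ for all $i$. By lower semicontinuity, $\liminf\mu_j\ge\l_\infty$. Thus $\mu_j<\l_\infty$ and $\mu_j\to\l_\infty$, and a subsequence of $(\mu_j)$ is strictly increasing and bounded.
\qed

\end{document}
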